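\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{asm}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}

\title{The square-root law for KPP front speeds\\ in three-dimensional steady flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider Kolmogorov--Petrovsky--Piskunov (KPP) fronts in a smooth, steady, periodic, mean-zero incompressible flow of amplitude $A$ in three dimensions. We prove that the front speed $c^*(A)$ is comparable to the square root of the effective diffusivity $D(A)$, uniformly in $A$ and in the direction, whenever the stagnation points of the flow are nondegenerate. This class is open and dense. It contains the Kolmogorov flow and almost all Arnold--Beltrami--Childress (ABC) flows, including the symmetric one. For these flows the result proves a conjecture that Lyu, Wang, Xin and Zhang based on particle computations, and it extends the planar theorem of Ryzhik and Zlato\v s. The main step is a Harnack inequality for the principal eigenfunction whose constant does not depend on the P\'eclet number.

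\smallskip\noindent
\textit{AMS subject classification:} 35K57, 35B45, 35B27, 37C10, 60J60.

\noindent
\textit{Keywords:} KPP front speeds; chaotic flows; effective diffusivity; principal eigenfunction; Harnack inequality.
\end{abstract}

\section{Introduction}

Stirring accelerates both the spreading of a passive tracer and the advance of a chemical reaction. A basic question of combustion theory is whether the first effect determines the second. The standard model is
\begin{equation}\label{kpp}
u_t=\Delta u+Av\cdot\nabla u+f(u),\qquad x\in\R^d,
\end{equation}
where $v$ is periodic, incompressible and of mean zero, and $f$ is a KPP reaction, so that $0<f(u)\le f'(0)u$ on $(0,1)$. Homogenization suggests that the minimal front speed $c^*(A)$ is about $2\sqrt{f'(0)D(A)}$, where $D(A)$ is the effective diffusivity. It justifies this only when $A$ is fixed and $f'(0)\to0$. For a fixed reaction and a strong flow, the speed is a large deviation quantity and could be governed by rare trajectories.

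In the plane the question is settled. Novikov and Ryzhik \cite{NR} treated cellular flows. Ryzhik and Zlato\v s \cite{RZ} proved $c^*\asymp\sqrt D$ for all steady flows, and Zlato\v s \cite{Z2} extended this to other reactions. In higher dimensions, $D(A)\to\infty$ implies $c^*(A)\to\infty$ \cite{RZ}, and the limits of $c^*(A)/A$ and $D(A)/A^2$ vanish together \cite{Z1}. These results give no comparison at intermediate rates of growth. Moreover, Zlato\v s \cite{Z2} showed that for $d\ge3$ the planar estimate cannot hold with constants independent of the flow.

This leaves the case of one three-dimensional flow at growing amplitude. Its streamlines are typically a mixture of regular and chaotic ones, and neither $c^*$ nor $D$ can be found by a boundary layer analysis. Lyu, Wang, Xin and Zhang \cite{LWXZ} computed $c^*(A)$ by an interacting particle method. They observed the relation $c^*(A)=O(\sqrt{D(A)})$ in the Kolmogorov flow and conjectured it for other three-dimensional chaotic flows.

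In this paper we prove the two-sided relation for every steady flow with nondegenerate stagnation points. We assume nothing about the global dynamics. As in \cite{NR,RZ}, the problem reduces to bounding the oscillation of the logarithm of a principal eigenfunction by its Dirichlet energy. In the plane this follows from the maximum principle, because curves have positive capacity. In three dimensions curves have zero capacity, so the eigenfunction might have a tall, thin ridge along a streamline. This difference between the dimensions is familiar from the regularity theory of divergence-free drifts \cite{SSSZ}.

We exclude such ridges by an induction on scales that follows the streamline. At each scale, one of four things happens:
\begin{itemize}\itemsep0pt
\item the streamline contracts a transverse direction;
\item it passes close to a stagnation point;
\item it wanders for a long time;
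\item it nearly closes up.
\end{itemize}
In the first three cases the function is almost constant, in measure, down to a much smaller scale. In the last case we enclose the streamline in a tube whose wall consists of better points, and we control the interior by a De Giorgi iteration.

Section 2 states the results and reduces them to an a priori estimate. Section 3 contains the Lagrangian estimates, and Section 4 carries out the induction. Section 5 applies the results to classical chaotic flows, and Section 6 lists what remains open. Two elementary lemmas are proved in the Appendix.

\section{Front speeds, effective diffusivity and the principal eigenfunction}

\subsection{Main results}

Let $\T^3=\R^3/\mathbb Z^3$. The following assumption holds throughout.

\begin{asm}\label{asm}
The field $v\in C^\infty(\T^3;\R^3)$ is divergence-free and has mean zero, and $\det Dv\ne0$ at every zero of $v$.
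\end{asm}

Fix $A\ge1$ and a unit vector $e$. For $\lambda\ge0$ there is a unique $H(\lambda)$ for which
\begin{equation}\label{eig}
\Delta h+Av\cdot\nabla h=H(\lambda)h
\end{equation}
has a positive solution with $e^{-\lambda e\cdot x}h$ periodic. The function $H$ is convex and increasing, and $H(0)=0$. The minimal speed of fronts of \eqref{kpp} moving in the direction $-e$ is
\begin{equation}\label{var}
c^*=\inf_{\lambda>0}\frac{f'(0)+H(\lambda)}{\lambda};
\end{equation}
see \cite{BHN,RZ}. Let $\psi=e\cdot x+\chi$ solve $\Delta\psi+Av\cdot\nabla\psi=0$, with $\chi$ periodic and of mean zero. The effective diffusivity is $D=\int_{\T^3}|\nabla\psi|^2\ge1$.

\begin{thm}\label{main}
There is a constant $C$, depending only on $v$, such that for all $A\ge1$, all $e$ and all KPP reactions $f$,
\[
\frac{\sqrt{f'(0)}}{C\big(1+\sqrt{f'(0)}\big)}\le\frac{c^*}{\sqrt D}\le C\sqrt{f'(0)}\big(1+\sqrt{f'(0)}\big).
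\]
If $f'(0)\le1$, then also
\[
\Big|\frac{c^*}{2\sqrt{f'(0)D}}-1\Big|\le Cf'(0)^{1/4}.
\]
\end{thm}

These estimates have the same form as the planar ones in \cite[Theorem 1.1]{RZ}. They follow from the next theorem.

\begin{thm}\label{harnack}
There are $C,\theta_0>0$, depending only on $v$, such that for all $A\ge1$ and all $e$ we have $\|\chi\|_\infty\le C\sqrt D$, and
\[
|\log h(p)-\log h(p')|\le C\sqrt{H(\lambda)}\qquad\text{whenever }|p-p'|\le2\text{ and }H(\lambda)\le\theta_0^2 .
\]
\end{thm}

\subsection{Reduction to an a priori estimate}

For $\lambda>0$, put
\[
\kappa=1/A,\qquad L=\kappa\Delta+v\cdot\nabla,\qquad\theta=\sqrt{H(\lambda)},\qquad\phi=\theta^{-1}\log h .
\]
Dividing \eqref{eig} by $h$ and integrating over a period cell gives $H=\int|\nabla\log h|^2$. Hence
\begin{equation}\label{phi}
L\phi=\kappa\theta(1-|\nabla\phi|^2),\qquad\|\nabla\phi\|_{L^2(\T^3)}=1,\qquad\phi(p+k)=\phi(p)+\beta\cdot k\quad(k\in\mathbb Z^3),
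\end{equation}
where $\beta=\lambda e/\theta$ and $|\beta|\le1$. Let $\cO=\sup_{|p-p'|\le2}|\phi(p)-\phi(p')|$.

\begin{pro}\label{apriori}
There are $C_1,\theta_0>0$, depending only on $v$, such that $\theta\le\theta_0$ and $\theta\cO\le1/20$ imply $\cO\le C_1$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{harnack}]
Decrease $\theta_0$ so that $C_1\theta_0\le1/40$. The quantity $\theta\cO$ is continuous in $\lambda$ and tends to $0$ as $\lambda\to0$. By Proposition \ref{apriori} it cannot reach $1/20$ while $\theta\le\theta_0$. So $\cO\le C_1$ in this whole range. For fixed $A$, perturbation of the simple eigenvalue gives $\phi\to\psi/\sqrt D$ as $\lambda\to0$, up to additive constants. This gives the bound on $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
This step follows \cite{RZ}. Let $\theta\le\theta_0$, and normalize $h$ so that the periodic function $g=\log h-\lambda\psi$ has mean zero. It solves $\Delta g+Av\cdot\nabla g=\theta^2-|\nabla\log h|^2$. Testing with $g$ and using Theorem \ref{harnack}, we get
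\[
(\theta-\lambda\sqrt D)^2\le\|\nabla g\|_2^2=\int g|\nabla\log h|^2\le C(\theta+\lambda\sqrt D)\theta^2 .
\]
Thus $X=\lambda\sqrt D/\theta$ satisfies $|X-1|\le C\sqrt\theta$. After decreasing $\theta_0$ we have $\frac12\le X\le2$. By \eqref{var},
\[
c^*/\sqrt D=\inf_{\theta>0}\frac{f'(0)+\theta^2}{\theta X}.
\]
Since $H(\lambda)/\lambda$ is nondecreasing, the quotient is at least $\theta_0/2$ for $\theta\ge\theta_0$.

Suppose that $f'(0)$ is small. The choice $\theta=\sqrt{f'(0)}$ gives $2\sqrt{f'(0)}(1+O(f'(0)^{1/4}))$. Values $\theta\ge8\sqrt{f'(0)}$ give at least $4\sqrt{f'(0)}$. Smaller values give at least $2\sqrt{f'(0)}(1-Cf'(0)^{1/4})$. This proves both claims for small $f'(0)$. For the other reactions, use monotonicity in $f'(0)$ for the lower bound and $\theta=\theta_0$ for the upper bound.
\end{proof}

\section{Lagrangian estimates for the principal eigenfunction}

In Sections 3 and 4 we assume $\theta\le1$ and $\theta\cO\le1/20$. In particular,
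\begin{equation}\label{comp}
|\log h(p)-\log h(p')|\le1+|p-p'|.
\end{equation}
The constants $C,c$ never depend on $\kappa$, $\theta$ or $e$. We write $\Phi_t$ for the flow of $v$ on $\R^3$, and $J_t=D\Phi_t$.

\subsection{Local estimates}

\begin{lem}\label{local}
We have $\|v\cdot\nabla\phi\|_{L^2(\T^3)}\le C\sqrt\kappa$ and $|\nabla\phi|\le C\kappa^{-3/4}$. For each $c>0$, on the set $\{|v|\ge c\}$,
\[
|\nabla\phi|\le C_c\kappa^{-1/2},\qquad|v\cdot\nabla\phi|\le C_c .
\]
\end{lem}

\begin{proof}
By \eqref{comp} we may normalize $h\asymp1$ on the bounded region under consideration. There $\|\nabla h\|_2\le C\theta$. Test $Lh=\kappa\theta^2h$ with $\zeta^2v\cdot\nabla h$, where $\zeta$ is a cutoff. After one integration by parts, the only term with second derivatives is $\frac\kappa2\int\zeta^2v\cdot\nabla|\nabla h|^2$, which we integrate by parts again. This gives $\int\zeta^2(v\cdot\nabla h)^2\le C\kappa\theta^2$, which is the first bound.

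The function $g(t,z)=h(\Phi_tp+\sqrt\kappa z)$ solves
\[
g_t+\Delta_zg+\tilde v\cdot\nabla_zg=\kappa\theta^2g,\qquad\tilde v=\kappa^{-1/2}\big(v(\Phi_tp+\sqrt\kappa z)-v(\Phi_tp)\big).
\]
The coefficient $\tilde v$ is smooth on $|z|\le1$, uniformly in $\kappa$. Interior parabolic estimates for the system satisfied by $\nabla_zg$ give, for a fixed $t'>0$,
\[
\kappa|\nabla h(p)|^2+\kappa^2|\nabla^2h(p)|^2\le C\kappa^{-1/2}\int_0^{t'}\!\!\int_{B(\Phi_tp,\sqrt\kappa)}|\nabla h|^2 .
\]
The double integral is at most $C\theta^2$. If $|v(p)|\ge c$ and $t'$ is small, each point belongs to the moving ball for a time $O(\sqrt\kappa)$, so the integral is at most $C\theta^2\sqrt\kappa$. The equation for $h$ then bounds $v\cdot\nabla h$.
\end{proof}

Lemma \ref{local} proves Proposition \ref{apriori} when $\kappa$ is bounded below. From now on $\kappa$ is small.

Choose $c_0>0$ so that the components of $\{|v|<2c_0\}$ are neighborhoods of the zeros of $v$ of diameter less than $1/4$. If $v$ has no zeros, this set is empty. There are $r_0>0$ and $t_0\in(0,\frac12]$ such that, whenever $|v(y)|\ge c_0$, the map
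\[
\Gamma_y(x,t)=\Phi_t(y+x),\qquad x\perp v(y),\quad|x|\le r_0,\quad|t|\le2t_0,
\]
is a uniformly bi-Lipschitz embedding into $\T^3$ with image in $\{|v|\ge c_0/2\}$. We write
\[
\Sigma(y,r)=\{y+x:x\perp v(y),\ |x|\le r\},\qquad\mathcal B_r=\{|x|\le r,\ |t|\le t_0\}.
\]
Let $m(y,r)$ be the median of $\phi$ on the disc $\Sigma(y,r)$.

Suppose that a transversal $\Sigma$ has a flow box of uniform length, and that $|t(p)|\le T$ with $T\ge1$. Then
\begin{equation}\label{hol}
\big\|\phi(\Phi_{t(p)}p)-\phi(p)\big\|_{L^2(\Sigma)}\le CT\sqrt\kappa .
\end{equation}
Indeed, the difference is at most $\int_{-T-1}^{T+1}|v\cdot\nabla\phi|(\Phi_sp')\,ds$ for each $p'$ on the segment of the flow box through $p$. Average over $p'$, and use Lemma \ref{local} and preservation of volume. Holonomy between uniformly transverse sections preserves flux, so it changes areas by bounded factors.

\subsection{Transport along trajectories}

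Let $dX=v(X)dt+\sqrt{2\kappa}\,dW$ with $X_0=p$. We fix a large exponent $C_0$, at least that of Lemma \ref{shadow}, and then a small exponent $c_*\le1/10$. We call $(p,T,\Lambda)$ \emph{admissible} if $\Lambda$ exceeds a constant depending on $v$, and
\[
1\le T\le\Lambda\le\kappa^{-c_*},\qquad\|J_t(p)\|\le\Lambda\quad(0\le t\le T).
\]
For such $T$, let $\mathcal G$ be the event $\sup_{t\le T}|\sqrt{2\kappa}W_t|\le\kappa^{1/4}$. The Gaussian tail bound gives, for each fixed $C$,
\begin{equation}\label{bad}
\E\big[\exp\big(CT+C\sup\nolimits_{t\le T}|\sqrt{2\kappa}W_t|\big);\,\mathcal G^c\big]\le\kappa^{10}.
\end{equation}

\begin{lem}\label{prob}
(a) If $(p,T,\Lambda)$ is admissible and $0\le t\le T$, then $\phi(p)$ is within $\kappa^{1/5}$ of a value of $\phi$ on the ball $B(\Phi_tp,\kappa^{1/5})$.

(b) Let $V\ni p$ be a domain of diameter at most $1/2$, and let $\tau$ be the exit time from $V$. Then $\E\tau\le C/\kappa$ and $\mathbb P(\tau>\kappa^{-2})\le\kappa^2$. If $|\phi(X_\tau)-a|\le B$ with probability at least $1-\kappa$, then $|\phi(p)-a|\le C(1+B)$.
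\end{lem}

\begin{proof}
(a) Put $Y=\phi(X_t)-\phi(p)-\kappa\theta t$. The Feynman--Kac formula says that $\E[(e^{\theta Y}-1)/\theta]=0$. By \eqref{comp}, Lemma \ref{local} and \eqref{bad}, the event $\mathcal G^c$ contributes at most $\kappa$ in absolute value. So $Y$ cannot exceed $4\kappa$ throughout $\mathcal G$, nor be less than $-4\kappa$ throughout $\mathcal G$. On $\mathcal G$, Lemma \ref{shadow} places $X_t$ in the stated ball. The values of $\phi$ on this ball form an interval, and the claim follows.

(b) There is a constant $C$, independent of the incompressible drift, such that the density of $X_{C/\kappa}$ on $\T^3$ is at most $3/2$ \cite[Lemma 5.6]{CKRZ}. With the Markov property, this gives the bounds on $\tau$. At the cost of doubling $B$, we may take $a$ to be a value of $\phi$ on $\partial V$. On $\overline V$, the function $\tilde h=(e^{\theta(\phi-a)}-1)/\theta$ is comparable to $\phi-a$, and it satisfies $|L\tilde h|\le C\kappa$ and $|\tilde h|\le C\kappa^{-3/4}$. Dynkin's formula finishes the proof.
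\end{proof}

For $Z\perp v(y)$, let $M_tZ$ be the orthogonal projection of $J_t(y)Z$ onto $v(\Phi_ty)^\perp$. Preservation of volume gives $|\det M_t|=|v(y)|/|v(\Phi_ty)|$.

\begin{lem}\label{grad}
Let $|v(y)|\ge c_0$, let $(y,T,\Lambda)$ be admissible, and let $\kappa^{1/4}\le r\le\Lambda^{-C_0}$. For each unit vector $Z\perp v(y)$ and each $0\le t\le T$,
\[
\|\partial_Z(\phi\circ\Gamma_y)\|_{L^2(\mathcal B_r)}\le C|M_tZ|\,\|\nabla\phi\|_{L^2(U_t)}+\Lambda^{C_0}r .
\]
Here $U_t\subset\T^3$ is the $\Lambda^{C_0}r$-neighborhood of the arc $\{\Phi_sy:|s-t|\le t_0\}$.
\end{lem}

\begin{proof}
Differentiating the Feynman--Kac formula gives
\[
\nabla\phi(p)=\E\big[w\,\mathcal J^{\mathsf T}\nabla\phi(X_t)\big],\qquad w=e^{-\kappa\theta^2t}h(X_t)/h(p),\qquad\mathcal J=\partial X_t/\partial p .
\]
Take $p=\Gamma_y(x,s)$ with $(x,s)\in\mathcal B_r$. On $\mathcal G$, Lemma \ref{shadow} places $X_t$ within $\Lambda^{O(1)}r$ of $\Phi_{t+s}y$. By \eqref{comp}, the values of $w$ on $\mathcal G$ are comparable with each other. Since $\E w=1$, they are bounded. The event $\mathcal G^c$ contributes at most $\kappa$, by \eqref{bad}.

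Write $J_t(y)Z=M_tZ+\sigma v(\Phi_ty)$. Since $|v(\Phi_ty)|=|J_tv(y)|\ge c_0\Lambda^{-2}$, we have $|\sigma|\le C\Lambda^3$. On $\mathcal G$, Lemma \ref{shadow} gives
\[
\mathcal J\,\partial_Z\Gamma_y(x,s)=J_s(\Phi_ty)M_tZ+\sigma v(X_t)+O(\Lambda^{O(1)}r).
\]
Now take the $L^2$ norm in $p$ inside the expectation. For each Brownian path, the map $p\mapsto X_t$ preserves volume on $\T^3$. The three terms therefore contribute at most $C|M_tZ|\|\nabla\phi\|_{L^2(U_t)}$, $C\Lambda^3\sqrt\kappa$ and $\Lambda^{O(1)}r$.
\end{proof}

\subsection{Estimates near stagnation points}

At a zero of $v$ the matrix $Dv$ is invertible and has trace zero. So its eigenvalues have real parts $b_1,b_2,-(b_1+b_2)$ with $b_1b_2>0$. We use Belitskii's theorem \cite{B}, for which see also \cite{ZLZ}; the passage from maps to flows is explained in \cite[Section 7]{N}. It states that a smooth flow is $C^1$ conjugate to its linearization near a hyperbolic zero if the eigenvalues satisfy
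\[
\operatorname{Re}\nu_i\ne\operatorname{Re}\nu_j+\operatorname{Re}\nu_k\quad\text{whenever}\quad\operatorname{Re}\nu_j<0<\operatorname{Re}\nu_k .
\]
In our case these sums are $-b_1$ and $-b_2$, so the condition holds.

Hence there are $C^1$ coordinates $(\xi,z)\in\R^2\times\R$ in which $\Phi_t$ (type I) or $\Phi_{-t}$ (type II) equals
\[
(e^{Bt}\xi,\ e^{-bt}z),\qquad\langle B\xi,\xi\rangle\ge\alpha|\xi|^2,\qquad b=\operatorname{tr}B\ge2\alpha>0 .
\]
For $t\ge0$ we have $e^{\alpha t}|\xi|\le|e^{Bt}\xi|\le e^{(b-\alpha)t}|\xi|$. After scaling, we may assume that the chart contains a large multiple of the cylinder $V_0=\{|\xi|<1,|z|<1\}$ and lies in $\{|v|<c_0\}$. Volumes and gradient norms in the chart are comparable to the original ones.

\begin{lem}\label{zero}
Near a zero of type I the following statements hold, and likewise with $z=-1$ in place of $z=1$.

(a) For each $m\ge1$ there are $C,c>0$ with this property. If $\kappa^c\le d\le c$, then there is a number $a_d$ such that
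\[
|\phi(\xi,1)-a_d|\le C(\log1/d)^{-1/2}
\]
for all $|\xi|\le d$ outside a set of area $d^m$.

(b) For each $c>0$, the oscillation of $\phi$ on the ball of radius $\kappa^c$ about the point $(0,1)$ is at most $C_c$.
\end{lem}

\begin{proof}
For $\omega\in S^1$, $t\ge0$ and $|z|\le e^{-bt}$, set
\[
G_t(\omega,z)=\int_0^1\phi(\Phi_{s-t}(\omega,z))\,ds,\qquad G=G_0 .
\]
The backward flow contracts the $\xi$ directions. Together with \eqref{hol}, this gives the $L^2$ bounds
\begin{equation}\label{Gt}
\|\partial_\omega G_t\|\le Ce^{-\alpha t},\qquad\|\partial_zG\|\le C,\qquad\|G_t-G\|\le C(1+t)\sqrt\kappa .
\end{equation}

(a) The trajectory from $(\xi,1)$, $\xi\neq0$, leaves $V_0$ at a point $(\omega,z)$ with $z\le|\xi|\le z^{\alpha/b}$. Choose $t$ with $e^{-bt}=d$, and put $\epsilon^2=d^{\alpha/b}$. Cut the strip $0<z\le d$ into rectangles of height $d$ and width comparable to $d/\epsilon^2$. Their preimages divide the disc $|\xi|\le d$ into sectors.

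Let $m'>m+1$ be large. By \eqref{Gt} and Lemma \ref{rect}, $G$ is within $C\epsilon\log(1/d)$ of a constant $a_i$ on the $i$th rectangle, outside a set of area $d^{m'}$. Discard also the set $z\le d^{m'}$. The remaining passage times are $O(\log1/d)$. Put $F(\xi)=\int_0^1\phi(\Phi_s(\xi,1))ds$. By \eqref{hol}, both $\phi(\xi,1)$ and $F(\xi)$ are within $C\sqrt\epsilon$ of $a_i$ on the $i$th sector, outside a set of total area $Cd^{m'-1}$.

It remains to compare the numbers $a_i$. Since $\|\nabla F\|_2\le C$, some dyadic annulus in $\{d^2\le|\xi|\le d\}$ carries energy $\mathcal E\le C/\log(1/d)$. We use the Courant--Lebesgue argument. On half of the circles of this annulus, $F$ has oscillation at most $C\sqrt{\mathcal E}$. The means of $F$ over all its circles differ by at most $C\sqrt{\mathcal E}$. So $|F-a_d|\le C\sqrt{\mathcal E}$ on the union $E$ of these good circles, for some $a_d$.

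Each circle crosses every sector, and $|\nabla_\xi\omega|\le d^{-C}$ on the annulus. Thus $E$ meets every sector in area at least $d^C$, with $C$ independent of $m'$. For large $m'$ this intersection contains a nonexceptional point. Hence $|a_i-a_d|\le C\sqrt{\mathcal E}$ for all $i$.

(b) Start $X$ in the ball and stop it when it leaves $\{|\xi|<1,|z|<2\}$. With probability at least $1-\kappa$, this happens before time $\kappa^{-2}$, and the noise on each unit time interval before then is at most $\kappa^{1/3}$. On that event, at integer times,
\[
|\xi_{j+1}|\le e^b|\xi_j|+C\kappa^{1/3},\qquad|z_{j+1}|\le e^{-b}|z_j|+C\kappa^{1/3},
\]
with the corresponding bounds at intermediate times. So the exit takes time at least $c'\log(1/\kappa)$, and it occurs at a point $(\omega,z)$ with $|z|\le\kappa^{c'}$, for some $c'>0$. By Lemmas \ref{local} and \ref{prob}(b), it suffices to show that $|G(\omega,z)-\bar G|\le C$ at such points, where $\bar G$ is the mean of $G$ on $S^1\times(-1,1)$.

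Let $d_j=2^j\sqrt\kappa$ for $0\le j\le J$, where $d_J\in[\frac18,\frac14]$. Let $t_j=\epsilon_0\min(j,J-j)$. Consider the rectangle centered at $(\omega,z)$ with height $d_j$ and width $d_je^{\alpha t_j}$. For small $\epsilon_0>0$, it lies in the strip $|z|\le e^{-bt_j}$. By \eqref{Gt} and Lemma \ref{rect}, the mean oscillation of $G$ on it is at most
\[
C\big(e^{-\alpha t_j/2}+(1+j)2^{-j}\big).
\]
These numbers have a bounded sum, and consecutive rectangles have comparable sides. The mean on the first rectangle is within $C$ of $G(\omega,z)$, by Lemma \ref{local}. The mean on the last is within $C$ of $\bar G$, by the Poincar\'e inequality.
\end{proof}

\section{Proof of the a priori estimate}

\subsection{Flat points}

Let $\gamma$ be the least value of $\alpha/(2b)$ over the zeros of $v$, or $\gamma=1/4$ if there are none. Put $K_1=2/\gamma$. We use five large constants
\[
K_2,\quad K,\quad K_3,\quad K_4,\quad N_0 .
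\]
They are chosen in this order, each large in terms of $v$ and of its predecessors. The symbol $n^{O(1)}$ denotes a power whose exponent is independent of all five. Since $\|\nabla\phi\|_2=1$, we can then fix $C_*\ge1$ so that every point with $|v|\ge2c_0$ is $N_0$-flat in the following sense.

\begin{dfn}
Let $N\ge N_0$. A point $y$ is \emph{$N$-flat} if $|v(y)|\ge c_0(1+1/N)$ and, for some unit vector $Z\perp v(y)$,
\[
\|\partial_Z(\phi\circ\Gamma_y)\|_{L^2(\mathcal B_{N^{-K}})}\le C_*N^{-\gamma}.
\]
We put $\Omega(N)=\sup\{|\phi(y)-m(y,N^{-K-1})|:y\text{ is $N$-flat}\}$, with $\sup\emptyset=0$.
\end{dfn}

Multiplicative constants in estimates for $\phi$ may depend on $C_*$. The geometric requirements that $N_0$ be large do not. The constant $\theta_0$ is chosen last.

\begin{lem}\label{flat}
If $N>\kappa^{-1/K_4}$, then $\Omega(N)\le C$. If $N\le\kappa^{-1/K_4}$, $y$ is $N$-flat and $n=N^{K+1}$, then there is a number $a$ such that
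\begin{equation}\label{const}
|\phi-a|\le\varepsilon:=CN^{-\gamma/2}\log N\quad\text{on }\Sigma(y,1/n),\text{ outside a set of area }n^{-3K}.
\end{equation}
\end{lem}

\begin{proof}
Let $F(x)$ be the average of $\phi\circ\Gamma_y(x,t)$ over $|t|\le t_0$. Apply Lemma \ref{rect} with $g=\tilde g=F$ on the centered rectangle with side $N^{-K}$ along $Z$ and other side $N^{-K-\gamma}$. This rectangle contains the disc $|x|\le N^{-K-1}$. Let $a$ be the mean of $F$ on it. Part (ii) of that lemma and \eqref{hol} give \eqref{const}.

If $N>\kappa^{-1/K_4}$, use part (i) on $O(\log N)$ dyadic generations, down to rectangles of diameter at most $\sqrt\kappa$. Lemma \ref{local} then gives $|F-a|\le C+CN^{-\gamma/2}\log N\le C$ pointwise. It also gives $|F(x)-\phi(y+x)|\le C$.
\end{proof}

The next proposition is the induction step.

\begin{pro}\label{step}
If $\theta_0$ is small and $N_0\le N\le\kappa^{-1/K_4}$, then
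\[
\Omega(N)\le\max\Big\{C,\ \sup_{N'\ge N^2}\Omega(N')\Big\}+C(\log N)^{-1/2}.
\]
\end{pro}

To prove it, fix an $N$-flat point $y$, and take $n,a,\varepsilon$ from Lemma \ref{flat}. All the medians $m(y,r)$ with $n^{-K-1}\le r\le1/n$ are within $\varepsilon$ of $a$. So it suffices to bound $|\phi(y)-a|$. Set
\[
\varrho=n^{-K_2},\qquad T_1=n^{2K_1+4},\qquad T=n^{4K_1+21}.
\]
Let $\mu(t)$ be the least singular value of $M_t$. Let $t_*$ be the first time $t\le T$ at which
\[
\mu(t)=1/n\qquad\text{or}\qquad|v(\Phi_ty)|=n^{-K_1},
\]
and put $t_*=T$ if there is no such time. For $t\le t_*$, the formula for $\det M_t$ gives $\|M_t\|\le Cn^{K_1+1}$. In the decomposition $J_tZ=M_tZ+\sigma(t)v(\Phi_ty)$ we have $|\dot\sigma|\le C|M_tZ|/|v(\Phi_ty)|$. Hence $(y,t_*,\Lambda)$ is admissible for some $\Lambda=n^{O(1)}$.

There are four cases.

\subsection{Trajectories that contract, approach a zero, or wander}

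\paragraph{Case 1: $\mu(t_*)=1/n$.}
Apply Lemma \ref{grad} with the contracted vector and $r=n^{-K}$. It shows that $y$ is $n$-flat. Thus $|\phi(y)-a|\le\Omega(n)+\varepsilon$.

\paragraph{Case 2: $\mu(t_*)>1/n$ and $|v(\Phi_{t_*}y)|=n^{-K_1}$.}
The point $\Phi_{t_*}y$ lies deep inside the cylinder $V_0$ of a zero. Let $t_1$ be the last time of entry before $t_*$. The speed at that time is bounded below, so $\|M_{t_1}\|\le Cn$. Consequently, suppose that a vector uniformly transverse to $v$ at time $t_1$ has shrunk by a factor $\eta$, modulo $v$, at a later time $t$. Then
\begin{equation}\label{shrink}
\mu(t)\le Cn\eta .
\end{equation}

If the zero had type II, the trajectory would enter through $|\xi|=1$ and reach $|\xi|\le Cn^{-K_1}$. The tangent vector to the entry circle would shrink by a factor $Cn^{-K_1\alpha/b}\le Cn^{-4}$. This contradicts $\mu(t_*)>1/n$. So the zero has type I. By symmetry we may assume that the entry point is $(\xi_0,1)$. Here $|\xi_0|\le Cn^{-K_1}$.

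Put $r_1=|\xi_0|^{K+1}$ if $|\xi_0|\ge\kappa^{1/K_3}$, and $r_1=\kappa^{1/K_3}$ otherwise. Let $r_1\le r\le\varrho$. By Lemma \ref{shadow}, the holonomy to the section $\{z=1\}$ maps $\Sigma(y,r)$ into the disc of radius $d=|\xi_0|+\sqrt r$ about the axis. We have $\kappa^{1/K_3}\le d\le2r^{1/(K+1)}$. Lemma \ref{zero}(a) with $m=4K+5$, together with \eqref{hol}, gives
\[
|m(y,r)-m(y,r')|\le C(\log1/r)^{-1/2}\qquad(r^2\le r'\le r).
\]
Summing over $r=\varrho,\varrho^2,\varrho^4,\dots$, we obtain
\begin{equation}\label{bridge}
|m(y,r_1)-a|\le C(\log N)^{-1/2}.
\end{equation}

Suppose first that $|\xi_0|\ge\kappa^{1/K_3}$, and put $n'=1/|\xi_0|\ge n$. The trajectory leaves $V_0$ after a time $t=O(\log n')$, and $|\xi_0|\ge e^{-(b-\alpha)t}$. At entry, the transverse vector $(B\xi_0,0)$ equals $(0,b)$ modulo $v$. By the exit it has therefore shrunk, modulo $v$, by a factor
\[
Ce^{-bt}/|\xi_0|\le Ce^{-\alpha t}\le C|\xi_0|^{\alpha/b}.
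\]
Since $n\le C(n')^{\gamma/2}$, \eqref{shrink} gives $\mu\le C(n')^{-3\gamma/2}$ at the exit time. Up to that time $\|J_t\|\le(n')^{O(1)}$. So Lemma \ref{grad} shows that $y$ is $n'$-flat. As $r_1=(n')^{-K-1}$, we get $|\phi(y)-m(y,r_1)|\le\Omega(n')$.

Suppose instead that $|\xi_0|<\kappa^{1/K_3}$. Then $\Phi_{t_1}$ maps $\Sigma(y,r_1)$ to within $\kappa^{1/(2K_3)}$ of the point $(0,1)$. Lemmas \ref{prob}(a) and \ref{zero}(b) bound the oscillation of $\phi$ on $\Sigma(y,r_1)$ by $C$. Thus $|\phi(y)-m(y,r_1)|\le C$.

In both situations, \eqref{bridge} gives the required bound.

\paragraph{Case 3: $t_*=T$, and $\operatorname{dist}_{\T^3}(\Phi_sy,y)>\varrho^2$ for all $2\le s\le T_1$.}
Take $r=n^{-K}$ in Lemma \ref{grad}, and consider the sets $U_j$ with $j\in4\mathbb N$ and $j\le T_1-1$. They are pairwise disjoint. Otherwise, two points of the trajectory, separated by a time in $[2,T_1]$, would be within $2\Lambda^{C_0}r$ of each other on $\T^3$. Flowing both backward with Lemma \ref{shadow} would give a return to within $\varrho^2$ of $y$.

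So $\|\nabla\phi\|_{L^2(U_j)}\le CT_1^{-1/2}$ for some $j$. Since $\|M_j\|T_1^{-1/2}\le C/n$, the point $y$ is $n$-flat. We conclude as in Case 1.

\subsection{Trajectories that nearly close up}

\paragraph{Case 4: $t_*=T$, and there is a return to within $\varrho^2$ at a time in $[2,T_1]$.}
After a small change of the return time, there are $\tau\in[1,T_1+1]$ and $k\in\mathbb Z^3$ with $\Phi_\tau y-k\in\Sigma(y,C\varrho^2)$. Define $\tau(x)$ near $\tau$, and $Q(x)\perp v(y)$, by
\[
\Phi_{\tau(x)}(y+x)=y+k+Q(x).
\]
This need not be the first return. By Lemma \ref{shadow}, $Q$ is defined and injective on a disc of radius $n^{-O(1)}$. On that disc,
\[
|Q(x)-DQ(0)x|\le n^{O(1)}(\varrho^2+|x|^2),\qquad|\nabla\tau(x)|\le n^{O(1)}.
\]

\emph{Step 1: an almost invariant norm.} Let $q=n^{2K_1+16}$, rounded to an integer, so that $q\tau\le T$. Put
\[
\|x\|^2=\frac1q\sum_{j=0}^{q-1}|M_{j\tau}x|^2 .
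\]
Then $|x|/n\le\|x\|\le Cn^{K_1+1}|x|$. Comparing the trajectories of $y$ and $\Phi_\tau y-k$ by Lemma \ref{shadow}, we find
\[
|M_{j\tau}DQ(0)x|=|M_{(j+1)\tau}x|+O(n^{O(1)}\varrho^2|x|).
\]
The sums telescope, so $\big|\|DQ(0)x\|^2-\|x\|^2\big|\le Cn^{-14}|x|^2\le Cn^{-12}\|x\|^2$. Therefore
\begin{equation}\label{inv}
\big|\|Q(x)\|-\|x\|\big|\le n^{-10}\varrho\qquad(\|x\|\le4\varrho).
\end{equation}

Put $\ell=\beta\cdot k$, so that $|\ell|\le C\tau$. By \eqref{hol}, the function $\phi(y+Q(x))+\ell-\phi(y+x)$ has $L^2$ norm at most $CT\sqrt\kappa$ on $\{\|x\|\le\varrho\}$. This set and its image under $Q$ correspond to subsets of $\Sigma(y,1/n)$ of area much larger than $n^{-3K}$. So \eqref{const} gives
\begin{equation}\label{ell}
|\ell|\le3\varepsilon .
\end{equation}

\emph{Step 2: a wall of flat points.} There are at least $n^4/3$ disjoint annuli $\{|\|x\|-\varrho'|<n^{-4}\varrho\}$ with $\varrho'\in[\varrho,2\varrho]$. For one of them, with radius $\varrho'=\varrho_*$, the integral of $|\nabla\phi|^2$ over $\Gamma_y(\text{annulus}\times[-2t_0,2t_0])$ is at most $3n^{-4}$. Define the thinner annulus
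\[
\mathcal A=\{x:|\|x\|-\varrho_*|\le n^{-5}\varrho\}.
\]

Let $x\in\mathcal A$, and let $y'$ be within $\kappa^{1/5}$ of $y+Q(x)$. By \eqref{inv}, the box $\Gamma_{y'}(\mathcal B_{n^{-K}})$ lies in the chosen region of small energy. Also $|v(y')|\ge c_0(1+1/n)$. So $y'$ is $n$-flat. The short holonomy from $\Sigma(y',n^{-K-1})$ to $\Sigma(y,1/n)$, with \eqref{hol} and \eqref{const}, gives $|m(y',n^{-K-1})-a|\le2\varepsilon$. Hence
\begin{equation}\label{yprime}
|\phi(y')-a|\le\Omega(n)+2\varepsilon .
\end{equation}

Consider the cylinder and its initial part,
\[
\cC=\{(x,t):\|x\|<\varrho_*,\ 0<t<\tau(x)\},\qquad\cC_0=\cC\cap\{t<t_0\}.
\]
The map $(x,t)\mapsto\Phi_t(y+x)$ immerses $\cC$ in $\T^3$. We give $\cC$ the induced metric, and regard $\phi$ and $v$ as defined on $\cC$. The multiplicity of the immersion is at most $C\tau$, because successive crossings of $\Sigma(y,r_0)$ are separated in time by at least $t_0$. Define
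\[
w=\phi-\ell\min(t/t_0,1).
\]
Then $w(x,0)=\phi(y+x)$ and $w(x,\tau(x))=\phi(y+Q(x))$.

Apply Lemma \ref{prob}(a) from the point $\Phi_t(y+x)$ for the time $\tau(x)-t$. With \eqref{ell} and \eqref{yprime}, it gives
\begin{equation}\label{wall}
|w-a|\le\sigma_0:=\Omega(n)+C\varepsilon\quad\text{for }x\in\mathcal A,\qquad|w-a|\le\cO+C\quad\text{on }\cC .
\end{equation}
We take $\theta_0$ so small that the second bound implies $\theta|w-a|\le1/10$.

\emph{Step 3: an energy inequality.} For $\sigma\ge\sigma_0$, put
\[
g_\sigma=(w-a-\sigma)_+,\qquad I(\sigma)=\frac{|\ell|}{\kappa t_0}\int_{\cC_0}g_\sigma+\int_\cC g_\sigma .
\]
The function $g_\sigma$ vanishes near the lateral boundary of $\cC$. Multiply \eqref{phi} by $g=g_\sigma$ and integrate over $\cC$.

The terms on the two ends of $\cC$ cancel. Indeed, after translation by $k$, the ends are the planar regions $\{\|x\|<\varrho_*\}$ and $Q(\{\|x\|<\varrho_*\})$, with opposite normals. On both of them $g=(\phi-a-\sigma)_+$. By \eqref{inv} their symmetric difference lies in $\mathcal A$, where this function vanishes.

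Since $v\cdot\nabla\phi=v\cdot\nabla w+(\ell/t_0)\mathbf 1_{\cC_0}$, we obtain
\begin{equation}\label{energy}
\Big|\int_\cC\nabla g\cdot\nabla\phi-\frac\ell{\kappa t_0}\int_{\cC_0}g\Big|\le\int_\cC\theta g\,(1+|\nabla\phi|^2).
\end{equation}

The passage between the induced metric and the coordinates $(x,t/\tau(x))$ costs only factors $n^{O(1)}$. Moreover $|\cC|\le n^{O(1)}\varrho^2$. The Poincar\'e, Sobolev and H\"older inequalities therefore give
\begin{equation}\label{sob}
\int_\cC g\le n^{O(1)}\|\nabla g\|_2,\qquad\int_\cC g^4\le|\cC|^{1/3}\|g\|_6^4\le n^{O(1)}\varrho^{2/3}\|\nabla g\|_2^4 .
\end{equation}
Since $\int_\cC|\nabla\phi|^2\le C\tau$ and $\theta g\le1/10$, the inequalities \eqref{energy} and \eqref{sob} imply that $I(\sigma_0)\le I_0$ for some $I_0=n^{O(1)}$.

On $\{g>0\}$ we have $|\nabla\phi-\nabla g|\le C|\ell|\mathbf 1_{\cC_0}$. Absorbing the quadratic term in \eqref{energy} gives
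\[
\|\nabla g_\sigma\|_2^2\le CI(\sigma)+C\ell^2|\{g_\sigma>0\}\cap\cC_0|.
\]
By Chebyshev's inequality, it follows that
\begin{equation}\label{cacc}
\|\nabla g_{\sigma+\delta}\|_2^2\le CI(\sigma)\qquad\text{for }\delta\ge\sqrt\kappa .
\end{equation}

\emph{Step 4: De Giorgi iteration.} Let $\partial_1$ be the derivative along the flat direction $Z$ of $y$, and let $\partial_2$ be the perpendicular derivative in $x$. For $\delta\ge\sqrt\kappa$, flatness and \eqref{cacc} give
\[
P:=\|\partial_1g_{\sigma+\delta}\|_{L^2(\cC_0)}\|\partial_2g_{\sigma+\delta}\|_{L^2(\cC_0)}\le C\min\{N^{-\gamma},I(\sigma)\}.
\]
We claim that
\begin{equation}\label{slice}
\int_{\cC_0}g_{\sigma+3\delta}\le CP(\delta^{-2}+\delta^{-3})\int_{\cC_0}g_\sigma .
\end{equation}

By Lemma \ref{local} and \eqref{ell}, $|\partial_tw|\le C$ on $\cC_0$. Divide $(0,t_0)$ into intervals of length $l\asymp\min(1,\delta)$ on which $w(x,\cdot)$ varies by at most $\delta/2$. In each interval choose a slice $t=s$ on which the product of the two derivative norms is at most $CP/l$. A compactly supported function on $\R^2$ satisfies
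\[
\int g^2\le\|\partial_1g\|_1\|\partial_2g\|_1\le|\{g\ne0\}|\,\|\partial_1g\|_2\|\partial_2g\|_2 .
\]
So for every $t$ in the same interval as $s$,
\[
\int g_{\sigma+3\delta}(x,t)\,dx\le\frac1\delta\int g_{\sigma+\delta}^2(x,s)\,dx\le\frac{CP}{l\delta}\,|\{g_{\sigma+\delta}(\cdot,s)>0\}|\le\frac{CP}{l\delta^2}\int g_\sigma(x,t)\,dx .
\]
Integration in $t$ proves \eqref{slice}.

For the other part of $I$, the estimates \eqref{sob} and \eqref{cacc} give
\begin{equation}\label{bulk}
\int_\cC g_{\sigma+3\delta}\le\delta^{-3}\int_\cC g_{\sigma+\delta}^4\le n^{O(1)}\varrho^{2/3}\delta^{-3}I(\sigma)^2 .
\end{equation}

Now set
\[
I_j=2^{-j}I_0,\qquad\delta_j=C_2\min\{N^{-\gamma},I_j\}^{1/4},\qquad\sigma_{j+1}=\sigma_j+3\delta_j,
\]
where $C_2\ge1$ is a large constant. Let $J$ be the first index with $I_J\le\kappa$. We show by induction that $I(\sigma_j)\le I_j$ for $j\le J$. For large $C_2$, the factor in \eqref{slice} is at most $1/4$. Also $\delta_j^{-3}I_j\le n^{O(1)}$, so the right side of \eqref{bulk} is at most $I_j/4$ when $K_2$ is large. This proves the induction step.

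Put $\bar\sigma=\sigma_J+\delta_J$. Then
\[
\bar\sigma\le\sigma_0+CN^{-\gamma/4}\log N,\qquad\|\nabla g_{\bar\sigma}\|_2^2\le C\kappa .
\]
Suppose that $g_{\bar\sigma}(0,0)\ge\eta:=\kappa^{1/5}$. By Lemma \ref{local}, $g_{\bar\sigma}\ge\eta/2$ for $|x|\le c\eta\sqrt\kappa$ and $0\le t\le c\eta$. Each slice of $g_{\bar\sigma}$ has compact support in the unit disc. The formula for the capacity of a planar disc gives $\|\nabla g_{\bar\sigma}\|_2^2\ge c\eta^3/\log(1/\kappa)$. This is impossible for small $\kappa$. Hence $\phi(y)-a\le\bar\sigma+\kappa^{1/5}$.

Steps 3 and 4 used only the absolute values of the source terms. They therefore apply equally to $(a-w-\sigma)_+$. We conclude that
\[
|\phi(y)-a|\le\Omega(n)+CN^{-\gamma/4}\log N .
\]
This completes Case 4 and the proof of Proposition \ref{step}. \qed

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
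Let $\Omega^*(N)=\sup_{N'\ge N}\Omega(N')$. Lemma \ref{flat} and Proposition \ref{step} give
\[
\Omega^*(N)\le\max\{C,\Omega^*(N^2)\}+C(\log N)^{-1/2}\qquad(N\ge N_0).
\]
They also give $\Omega^*(N)\le C$ for $N>\kappa^{-1/K_4}$. Iterate along the sequence $N_0^{2^j}$. The errors form a geometric series, so $\Omega(N_0)\le C$.

Every point $y$ with $|v(y)|\ge2c_0$ is $N_0$-flat. So $\phi(y)$ is within $C$ of $m(y,N_0^{-K-1})$. The radius here is a fixed constant. By Lemma \ref{local} and the Poincar\'e inequality, this median is within $C$ of the mean of $\phi$ on $B(y,1)$. These means differ by at most $C$ at points a bounded distance apart. Finally, Lemma \ref{prob}(b) extends the bound from the boundary to the interior of each component of $\{|v|<2c_0\}$. Thus $\cO\le C_1$.
\end{proof}

\section{Applications to chaotic flows}

\subsection{Flows covered by the theorem}

Assumption \ref{asm} is open in the $C^1$ topology. It is also dense among smooth mean-zero incompressible flows. Indeed, the fields $e_i\sin2\pi x_j$ and $e_i\cos2\pi x_j$ with $i\ne j$ span $\R^3$ at every point. By Sard's theorem, adding almost any combination of them makes all zeros nondegenerate.

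The following examples have period $2\pi$, which can be scaled to $1$. For the Kolmogorov flow $v=(\sin x_3,\sin x_1,\sin x_2)$, we have $\det Dv=\pm1$ at each zero. The ABC flow is
\[
v=(a\sin x_3+c\cos x_2,\ b\sin x_1+a\cos x_3,\ c\sin x_2+b\cos x_1).
\]
At a zero, put $p_1=b\sin x_1$, $p_2=c\sin x_2$ and $p_3=a\sin x_3$. Then
\[
p_1^2+p_3^2=a^2,\qquad p_1^2+p_2^2=b^2,\qquad p_2^2+p_3^2=c^2,\qquad\det Dv=-2p_1p_2p_3 .
\]
This proves the following corollary.

\begin{cor}
The relation $c^*(A)\asymp\sqrt{D(A)}$ holds, uniformly in $A\ge1$ and in the direction, for the Kolmogorov flow and for an open dense set of smooth flows. It holds for every ABC flow in which none of $a^2,b^2,c^2$ is the sum of the other two, and in particular for $a=b=c=1$.
\end{cor}

\subsection{A criterion for front speed-up}

In every dimension, $D(A)$ stays bounded if $v\cdot\nabla\eta=v\cdot e$ has a solution $\eta\in H^1$, and tends to infinity otherwise \cite[Proposition 1.2]{RZ}. Theorem \ref{main} therefore gives the three-dimensional form of \cite[Corollary 1.3]{RZ}. Its unbounded half was already proved there; the bounded half is the new one.

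\begin{cor}
Under Assumption \ref{asm}, $c^*(A)$ stays bounded as $A\to\infty$ if $v\cdot\nabla\eta=v\cdot e$ has a solution in $H^1(\T^3)$. Otherwise $c^*(A)\to\infty$.
\end{cor}

\subsection{The invariant measure of the particle method}

The method of \cite{LWXZ} samples the invariant measure of a Feynman--Kac semigroup. The density of this measure is the adjoint principal eigenfunction, that is, the periodic factor of $h$ for the pair $(-v,-e)$. By Theorem \ref{harnack}, this density is $1+O(\sqrt{H(\lambda)})$, uniformly in $A$, whenever $H(\lambda)\le\theta_0^2$. The proof of Theorem \ref{main} shows that the minimizer in \eqref{var} has $H=O(f'(0))$ for slow reactions. So, for such reactions, the measure that determines the front speed is close to uniform at every P\'eclet number.

\section{Conclusion}

For steady three-dimensional flows with nondegenerate stagnation points, the effective diffusivity determines the KPP front speed up to a bounded factor at all amplitudes. For slow reactions the factor is close to $2\sqrt{f'(0)}$. The constants depend on the flow, as the examples of \cite{Z2} show that they must. The theorem compares the two quantities and does not identify their common rate of growth for a given flow.

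Two cases are not covered. The first is that of degenerate stagnation points, where Lemma \ref{zero} is unavailable. The second is that of time-periodic three-dimensional flows, which were also computed in \cite{LWXZ}. For these flows the transversals have dimension three, whereas our argument uses the scale invariance of the Dirichlet energy on two-dimensional transversals.

\appendix
\section{Two elementary lemmas}

\begin{lem}\label{shadow}
There is an exponent $C_0$ with the following property. Suppose that $\|J_t(y)\|\le\Lambda$ for $0\le t\le T$, where $1\le T\le\Lambda$ and $\Lambda$ exceeds a constant depending on $v$. Let
\[
Y_t=p+\int_0^tv(Y_s)\,ds+\zeta_t,\qquad|p-y|+\sup_t|\zeta_t|\le r\le\Lambda^{-C_0},
\]
and let $\dot{\mathcal J}=Dv(Y)\mathcal J$ with $\mathcal J_0=\mathrm{Id}$. Then
\[
|Y_t-\Phi_ty|+\|\mathcal J_t-J_t(y)\|\le\Lambda^{C_0}r\qquad(0\le t\le T).
\]
The same holds on any subinterval, in either time direction.
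\end{lem}

\begin{proof}
Since $\det J_s=1$, every propagator $J_tJ_s^{-1}$ has norm at most $\Lambda^3$. The error $E=Y-\zeta-\Phi_ty$ solves $\dot E=Dv(\Phi_ty)E+O(r+|E|^2)$. Variation of constants gives $\sup|E|\le C\Lambda^4(r+\sup|E|^2)$. By continuity, $\sup|E|\le C\Lambda^4r$. A second variation of constants gives $\sup\|\mathcal J-J\|\le C\Lambda^8r\sup\|\mathcal J\|$, and the claim follows.
\end{proof}

\begin{lem}\label{rect}
Let $R$ be a rectangle with $|R|\le1$, whose sides in the directions $1$ and $2$ are comparable to $d/\epsilon^2$ and $d$. Suppose that, in $L^2(R)$,
\[
\|\partial_1\tilde g\|\le C\epsilon^2,\qquad\|\partial_2g\|\le C,\qquad\|g-\tilde g\|\le\nu .
\]
Write $g_{R'}$ for the mean of $g$ on $R'$.

(i) On $R$ and on each dyadic subrectangle $R'$, the mean of $|g-g_{R'}|$ is at most $C(\epsilon+\nu|R'|^{-1/2})$.

(ii) If $\nu^2/\epsilon^2\le\eta\le\frac12|R|$, then $|g-g_R|\le C\epsilon\log(1/\eta)$ outside a set of area $\eta$.
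\end{lem}

\begin{proof}
Let $R'$ have height $d'$, and let $P_i$ denote averaging in the direction $i$ on $R'$. Write
\[
g-g_{R'}=(1-P_2)g+(1-P_1)P_2\tilde g+(1-P_1)P_2(g-\tilde g).
\]
The one-dimensional Poincar\'e inequality gives, with all norms in $L^2(R')$,
\[
\|g-g_{R'}\|\le Cd'\big(\|\partial_2g\|+\epsilon^{-2}\|\partial_1\tilde g\|\big)+\|g-\tilde g\| .
\]
Since $d'\asymp\epsilon|R'|^{1/2}$, this proves (i).

For (ii), subdivide $R$ dyadically until the cells have area comparable to $\eta$. By (i), each cell mean is within $C\epsilon\log(1/\eta)$ of $g_R$. Square the last display and sum over the cells. The difference between $g$ and its cell means then has squared $L^2$ norm at most $C\epsilon^2\eta$. Chebyshev's inequality completes the proof.
\end{proof}

\end{document}
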